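\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\sD}{\mathscr D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eqd}{\stackrel{d}{=}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\title{Brownian Loops, Layering Fields and a\\ L\'evy--It\^o Theorem for Conformally Invariant Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

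\begin{document}
\maketitle

\begin{abstract}
We determine the structure of conformally invariant planar fields that split, in every simply connected subdomain, into a copy of themselves and an independent remainder. The Gaussian free field and the layering number of the Brownian loop soup are both of this type. We assume that the remainder is locally bounded and has no fixed discontinuities. We do not assume harmonicity, moments, or the presence of loops. Every such field is the sum of a Gaussian part and a jump part. The Gaussian parts correspond to measures on the spherical unitary dual of $PSL_2(\R)$, with the free field at the trivial representation. The jumps are necessarily carried by filled Brownian loops: up to a locally finite thinning, the L\'evy measure is the Brownian loop measure with an independent M\"obius invariant function placed inside each loop. In particular, continuous remainders force Gaussianity. As applications, we compute the spectral measure of the high intensity limit found by Camia, Gandolfi, Peccati and Reddy, and show that no non-Gaussian model with the splitting property has a limit that is free up to a smooth correction.
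\end{abstract}

\section{Introduction}

\subsection{Background and motivations}

Take a Brownian loop soup \cite{LW} in a planar domain $D$, give each loop a random sign, and let the \emph{layering number} $N_D(z)$ be the sum of the signs of the loops surrounding $z$. This is a random generalized function. Its exponentials $e^{i\beta N_D}$ are the layering fields of \cite{CGK}, a conformally covariant version of a model of Freivogel and Kleban \cite{FK}. Camia, Gandolfi, Peccati and Reddy \cite{CGPR} proved that at high intensity they converge to a tilted imaginary chaos of the Gaussian field with covariance
\[
K^{loop}_D(z,w)=\mu^{loop}(\gamma:\gamma\subset D,\ \gamma\text{ surrounds $z$ and $w$}).
\]
Unexpectedly, this conformally invariant Gaussian field is not the Gaussian free field (GFF).

The layering number, its Gaussian limit and the GFF have two properties in common. They are conformally invariant, and the field in $D$ is the field in $D'\subset D$ plus an independent remainder. These are planar analogs of the stationarity and independence of increments that define a L\'evy process. When the remainder is \emph{harmonic} in $D'$, a theorem of Berestycki, Powell and Ray \cite{BPR,BPR2} says that the field is a multiple of the GFF. The other two examples show that harmonicity is essential to that conclusion.

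This raises the question of which fields exist when harmonicity is dropped. In particular, is the Brownian loop soup one construction among many, or is it forced? The place of the loop soup among conformally invariant models is singled out as the main open question in \cite{CFGK}. We answer the question above with an analog of the L\'evy--It\^o decomposition, in which filled Brownian loops are the only possible jumps.

\subsection{Main results}

A \emph{conformal map} is an injective holomorphic map. Let $\D$ be the unit disk, and let $\sD$ be the class of domains $g(\D)$ with $g$ conformal near $\overline\D$. Let $\cH$ be the real Sobolev space $H^{-1}(\C)$. If $g$ is conformal near the compact support of $f\in\cH$, we write $g_*f=f\circ g^{-1}$, extended by zero.

\begin{definition}
A \emph{conformal L\'evy field} is a family $(X_D)_{D\in\sD}$ of random elements of $\cH$, with $X_D$ supported in $\overline D$, such that:
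\begin{itemize}
\item[(A1)] $g_*X_D\eqd X_{g(D)}$ whenever $g$ is conformal near $\overline D$;
\item[(A2)] if $D'\Subset D$, then $X_D\eqd X_{D'}+R_{D,D'}$ for some $R_{D,D'}$ independent of $X_{D'}$.
\end{itemize}
The field is \emph{regular} if every remainder $R_{D,D'}$ is a.s.\ a locally bounded function in $D'$ and, for each fixed $z\in D'$, is a.s.\ continuous at $z$. It has \emph{continuous remainders} if every $R_{D,D'}$ is a.s.\ a continuous function in $D'$.
\end{definition}

Continuity at $z$ means that the essential oscillation on small disks around $z$ tends to zero. We now describe two families of examples.

\medskip
\noindent\emph{Gaussian fields.} Let $d_D$ be the hyperbolic distance in $D$, with curvature $-1$. The Green function is $G_D=-\log\tanh(d_D/2)$. For $\ell\ge0$, the \emph{spherical function} $S_\ell$ solves
\[
S_\ell''(r)+\coth(r)\,S_\ell'(r)+\ell\,S_\ell(r)=0,\qquad S_\ell(0)=1,\quad S'_\ell(0)=0.
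\]
Given a finite measure $m$ on $[0,\infty)$, put
\begin{equation}\label{eq:Km}
\Phi_m=\int S_\ell\,m(d\ell),\qquad K^m_D(z,w)=\int_{d_D(z,w)}^\infty\frac{\Phi_m(r)}{\sinh r}\,dr,
\end{equation}
with $K^m_D=0$ outside $D\times D$. We call $m$ \emph{admissible} if
\begin{equation}\label{eq:DF}
\int_0^{1/2}\frac{\omega_m(r)}{r\sqrt{\log(1/r)}}\,dr<\infty,\qquad\text{where}\quad \omega_m(r)^2=\int\min(1,\ell r^2)\,m(d\ell).
\end{equation}
We will see that $K_D^m$ is the covariance of a centered Gaussian element $\mathcal G^m_D$ of $\cH$. For $m=\delta_0$ it is the GFF.

\medskip
\noindent\emph{Decorated layering numbers.} Let $\mu$ be the image of the Brownian loop measure $\mu^{loop}$ under the map that fills in a loop. It is carried by closed Jordan domains $U$. Let $g_U$ be a Riemann map from $\D$ onto the interior of $U$. A \emph{decoration measure} is a measure $\Pi$ on $L^\infty(\D)\setminus\{0\}$ that is invariant under $h\mapsto h\circ M$ for all M\"obius automorphisms $M$ of $\D$, and satisfies $\Pi(\|h\|_\infty>t)<\infty$ for all $t>0$. Define
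\[
\nu^\Pi_D=\text{the image of }\ \one_{\{U\subset\overline D\}}\,\mu(dU)\,\Pi(dh)\ \text{ under }\ (U,h)\mapsto h\circ g_U^{-1},
\]
where $h\circ g_U^{-1}$ is extended by zero. This does not depend on the choice of $g_U$. If $\Pi$ gives mass $\lambda/2$ to each of the constant functions $\pm1$, then $\nu_D^\Pi$ is the L\'evy measure of $N_D$ at intensity $\lambda$.

\begin{theorem}[L\'evy--It\^o decomposition]\label{thm:main}
Let $(X_D)$ be a regular conformal L\'evy field. There are a unique admissible measure $m$ and a decoration measure $\Pi$ such that, for every $D\in\sD$,
\[
X_D\eqd\mathcal G^m_D+J_D,
\]
where $J_D$ is independent of $\mathcal G^m_D$ and is infinitely divisible without Gaussian part, and its L\'evy measure $\nu_D$ satisfies
\begin{equation}\label{eq:thin}
\nu_D\le\nu^\Pi_D,\qquad(\nu^\Pi_D-\nu_D)\big(f:\|f\|_{L^\infty(V)}>t\big)<\infty\quad\text{for all }V\Subset D,\ t>0.
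\end{equation}
Conversely, $(\mathcal G^m_D)$ is a regular conformal L\'evy field for every admissible $m$. So is the centered jump field with L\'evy measures $\nu_D^\Pi$, for every finite decoration measure $\Pi$ carried by uniformly bounded functions that are continuous at $0$.
\end{theorem}

\begin{proof}
Infinite divisibility is Proposition \ref{p:id}. The jump part is identified in Proposition \ref{p:jump}, and the Gaussian part in Propositions \ref{p:nec} and \ref{p:suff}. The converse follows from Propositions \ref{p:exist} and \ref{p:suff}.
\end{proof}

\begin{theorem}[Continuous remainders]\label{thm:cont}
The conformal L\'evy fields with continuous remainders are exactly the Gaussian fields $b\one_D+\mathcal G^m_D$, with $b\in\R$ and $m$ admissible.
\end{theorem}

This is proved in Section \ref{ss:cont}. The next two results, proved in Section \ref{s:high}, concern the high intensity limit of \cite{CGPR}.

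\begin{theorem}[Spectral measure of the layering limit]\label{thm:loop}
We have $K^{loop}_D=K_D^{m}$, where $m$ is the admissible measure given, in the variable $\tau>0$ defined by $\ell=\frac14+\tau^2$, by
\begin{equation}\label{eq:mloop}
m(d\tau)=\frac{\pi^2\,\Gamma(8/3)}{25\cdot2^{2/3}}\;\frac{\tau\sinh(\pi\tau)\,d\tau}{\cosh^2(\pi\tau)\,\big|\Gamma(\frac34+\frac{i\tau}2)\,\Gamma(\frac{19}{12}+\frac{i\tau}2)\big|^2}.
\end{equation}
\end{theorem}

\begin{corollary}[No free limits]\label{cor:nofree}
Let $(X_D)$ be a centered conformal L\'evy field with finite second moments, not assumed regular. If its covariance on $\D\times\D$ is $-c\log|z-w|$ plus a $C^4$ function, then the field is Gaussian.
\end{corollary}

The normalized sum of many independent copies of a field has the same covariance as the field. So the high intensity limit of a non-Gaussian conformal L\'evy field is never a multiple of the GFF, even up to a smooth change of covariance.

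\begin{remark}\leavevmode
\begin{enumerate}
\item The values $\ell=0$, $0<\ell<1/4$ and $\ell\ge1/4$ correspond to the trivial representation, the complementary series and the spherical principal series of $PSL_2(\R)$. The GFF is therefore one of a continuum of extremal fields, while the limit in \cite{CGPR} is a superposition of principal series fields.
\item The thinning in \eqref{eq:thin} cannot be removed from the statement. In the definition of $N_D$, keep only the filled loops $U$ for which the annulus $D\setminus U$ has modulus at least $1$. The modulus is conformally invariant and increases with $D$, and only finitely many discarded loops meet a given $V\Subset D$. The result is again a regular conformal L\'evy field.
\item We do not describe all possible thinnings, nor decide which infinite measures $\Pi$ occur. Multiply connected domains and fields rougher than $H^{-1}$ are not treated.
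\end{enumerate}
\end{remark}

\subsection{Relations to the existing literature}

\noindent\emph{Characterizations of the free field.} Our axioms are modeled on those of \cite{BPR}, with harmonicity removed. The fourth moment assumption of \cite{BPR} was relaxed in \cite{BPR2}, and other dimensions and fractional fields are considered in \cite{AP,AW}. In these works the remainder solves a prescribed equation, and one field is singled out. Hadamard's formula, which drives our analysis of the Gaussian part, was used to construct the GFF in \cite{HN}.

\medskip
\noindent\emph{Conformal restriction.} Werner \cite{W} proved that outer boundaries of Brownian loops give the only nontrivial measure on simple loops with conformal restriction, up to a constant. Bauer \cite{Bauer} gave an elementary proof. Uniqueness for nonzero central charge is proved in \cite{BJ,CG}, and the possible restriction laws are studied in \cite{MP}. These results start from a measure on loops that obeys an exact restriction formula. We start from a measure on distributions that is only monotone in the domain, and we derive both the loops and the restriction property. Our last step, in Lemmas \ref{l:cocycle} and \ref{l:werner}, is an adaptation of Werner's argument. Polynomial vector fields act on loop measures in \cite{CP,GQW,BJ}. The approximation of isotopies by compositions of flows follows the method of Anders\'en and Lempert \cite{AL}.

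\medskip
\noindent\emph{Layering fields.} Constant decorations give the models with random weights of \cite{FoK}. Real exponentials of the layering number are studied in \cite{Maitra}. The kernel $K^{loop}$ was computed in \cite{HWZ} by integrating a formula for SLE$_{8/3}$ bubbles \cite{BV}. That formula is a product of two Poisson kernels and a function of the hyperbolic distance. Section \ref{s:gauss} shows that this structure is general.

\medskip
\noindent\textbf{Notation.} We write $B_{z,r}$ for the open disk with center $z$ and radius $r$, $r_D(z)$ for the conformal radius, and $|m|$ for the total mass of $m$. For an open set $V$ and $f\in\cH$, let $\|f\|_V=\sup|f(\varphi)|$ and $\osc_Vf=\sup|f(\varphi)-f(\psi)|$. Both suprema run over probability densities $\varphi,\psi\in C_c^\infty(V)$. Thus $\|f\|_V$ is the $L^\infty(V)$ norm, and it may be infinite. Note that no element of $\cH$ has a single point as its support.

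\medskip
\noindent\textbf{Organization of the paper.} Section \ref{s:prelim} collects known facts. Section \ref{s:general} proves infinite divisibility. Sections \ref{s:jump} and \ref{s:gauss} identify the jump part and the Gaussian part, and Section \ref{s:high} treats high intensity limits. The Appendix contains an estimate on spherical functions.

\section{Preliminaries}\label{s:prelim}

\subsection{The Brownian loop measure}

We use the following facts from \cite{LW,W}. Almost every $U$ is a closed Jordan domain whose boundary has zero area. The sets $U$ of diameter larger than $\varepsilon$ inside a fixed bounded set have mass $O(\varepsilon^{-2})$. A conformal map $g$ on a simply connected domain $D$ sends $\mu|_{\{U\subset D\}}$ to $\mu|_{\{U\subset g(D)\}}$. Finally, for bounded simply connected domains $D'\subset D$ and $z\in D'$,
\begin{equation}\label{eq:werner}
\mu(z\in U,\ U\subset D,\ U\not\subset D')=\frac15\log\frac{r_D(z)}{r_{D'}(z)}.
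\end{equation}
This is \cite[Proposition 3]{W}, with the constant from \cite[Lemma A.1]{CGK}. We need an abstract version of it.

\begin{lemma}\label{l:cocycle}
Let $\Lambda(D,D')\in[0,\infty)$ be defined for $D,D'\in\sD$ with $0\in D'\Subset D$. Suppose that $\Lambda(D,D'')=\Lambda(D,D')+\Lambda(D',D'')$, and that $\Lambda$ is invariant under maps $g$ conformal near $\overline D$ with $g(0)=0$ and $g'(0)>0$. Then $\Lambda(D,D')=c\log(r_D(0)/r_{D'}(0))$ for some $c\ge0$.
\end{lemma}

\begin{proof}
Scaling, additivity and positivity give $\Lambda(r\D,r'\D)=c\log(r/r')$. Hence $A(D)=\Lambda(D,\varepsilon\D)+c\log\varepsilon$ does not depend on small $\varepsilon$. Moreover $\Lambda(D,D')=A(D)-A(D')$, so $A$ is increasing, and $A(r\D)=c\log r$. Write $D=g(\D)$ with $g(0)=0$ and $g'(0)>0$. By invariance, $A(D)=A(g(r\D))-c\log r$. The domain $g(r\D)$ lies between centered disks of radii $rg'(0)(1\pm O(r))$. Letting $r\to0$ gives $A(D)=c\log g'(0)$.
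\end{proof}

\subsection{Green functions and spherical functions}\label{ss:had}

Let $D'\Subset D$ belong to $\sD$. A conformal map from a round annulus onto $D\setminus\overline{D'}$ extends across both boundary circles. The images of the concentric circles bound a smooth increasing family $(D_s)_{s\in[0,1]}$ in $\sD$, with $D_0=D'$ and $D_1=D$, which we call the \emph{chain} from $D'$ to $D$. By reflection, the normalized Riemann maps of the $D_s$ extend to a common neighborhood of $\overline\D$, where they depend continuously on $s$.

If the boundaries of a smooth family $D_s$ move outward with normal speed $v_s$, \emph{Hadamard's formula} (see, e.g., \cite{HN}) states that
\begin{equation}\label{eq:had}
\partial_sG_{D_s}(z,w)=H_s(z,w):=\frac1{2\pi}\int_{\partial D_s}\partial_nG_{D_s}(\zeta,z)\,\partial_nG_{D_s}(\zeta,w)\,v_s(\zeta)\,|d\zeta|.
\end{equation}
On the diagonal it gives $\partial_s\log r_{D_s}(z)=H_s(z,z)$.

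We also use the \emph{Bochner--Godement theorem} for the hyperbolic plane \cite{Gangolli}. The continuous positive definite kernels on $\D$ that depend only on $d_\D$ are exactly the kernels $\Phi_m(d_\D)$ with $m$ finite, and $m$ is unique. In particular $|\Phi_m|\le|m|$. A bounded measurable function of $d_\D$ that is positive definite against test functions agrees a.e.\ with such a kernel \cite[Section 3.3]{Folland}.

Since $dG=-dr/\sinh r$ when $G=-\log\tanh(r/2)$, definition \eqref{eq:Km} can be written as
\begin{equation}\label{eq:Fm}
K^m_D=F_m(G_D),\qquad F_m(0)=0,\qquad F_m'(G_D)=\Phi_m(d_D).
\end{equation}
Consequently $|K^m_D|\le|m|\,G_D$.

\section{A general class of fields}\label{s:general}

From now on $(X_D)$ is a conformal L\'evy field. We use two classical facts on separable Hilbert spaces \cite[Chapter VI]{Par}. Limits of row sums of uniformly infinitesimal independent arrays are infinitely divisible. An infinitely divisible law is a shift of the convolution of a centered Gaussian law and a generalized Poisson law, and its Gaussian covariance and L\'evy measure are unique.

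\subsection{Infinite divisibility}

\begin{proposition}\label{p:id}
The variables $X_D$ and $R_{D,D'}$ are infinitely divisible.
\end{proposition}

\begin{proof}
By (A1), the law of $X_{D_s}$ is weakly continuous along any chain. The same holds for $D_s=g(s\D)$, $s\in[0,1]$, with $X_{D_0}=0$, because $\|f(\cdot/s)\|_\cH\le s\|f\|_\cH$.

In either case, let $s_n<t_n$ tend to a common limit $s$. The remainders $R_{D_{t_n},D_{s_n}}$ are tight, being differences of tight sequences. The characteristic functional $\chi$ of any limit point satisfies $\chi\,\chi_s=\chi_s$, where $\chi_s$ is that of $X_{D_s}$. So $\chi=1$ near the origin, and the limit point is $\delta_0$. Thus the remainders along fine partitions of $[0,1]$ are uniformly infinitesimal.

Iterating (A2) along $g(s\D)$ shows that $X_{g(\D)}$ is infinitely divisible. Its characteristic functional therefore has no zeros, so (A2) determines the law of $R_{D,D'}$. This law is then the convolution of the laws of the remainders along any partition of the chain from $D'$ to $D$. Hence it is infinitely divisible too.
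\end{proof}

Let $K_D$ and $\nu_D$ be the Gaussian covariance and the L\'evy measure of $X_D$. By uniqueness they are conformally invariant, and both live on distributions supported in $\overline D$. The Gaussian part of $R_{D,D'}$ has covariance $K_D-K_{D'}$. Its L\'evy measure $\rho_{D,D'}$ satisfies
\begin{equation}\label{eq:mono}
\nu_D=\nu_{D'}+\rho_{D,D'}.
\end{equation}

\subsection{Consequences of regularity}

The following symmetrization bound is standard; compare \cite{Ros}.

\begin{lemma}\label{l:sym}
Let $R$ be infinitely divisible in $\cH$, with Gaussian part $Y$ and L\'evy measure $\rho$. Let $q:\cH\to[0,\infty]$ be a measurable seminorm. Then, for $t>0$,
\[
\max\big\{\P(q(Y)>t),\ 1-e^{-2\rho(q>t)}\big\}\le4\,\P(q(R)>t/2).
\]
\end{lemma}

\begin{proof}
Let $\widetilde R$ be the difference of two independent copies of $R$, so that $\P(q(\widetilde R)>t)\le2\P(q(R)>t/2)$. If $q(x)>t$, then for any $y$ one of $q(y+x)$ and $q(y-x)$ exceeds $t$. Since $\widetilde R$ has the independent symmetric summand $\sqrt2Y$, the first bound follows.

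Let $A\subset\{q>t\}$ have finite mass. Then $\widetilde R$ has an independent summand $\sum_{i\le N}\epsilon_if_i$, where $N$ is Poisson with mean $2\rho(A)$, the $f_i$ lie in $A$, and the $\epsilon_i$ are independent fair signs. Conditioning on everything except $\epsilon_1$ gives $\P(q(\widetilde R)>t)\ge\frac12\P(N\ge1)$. Now let $A$ increase to $\{q>t\}$.
\end{proof}

\begin{lemma}\label{l:reg}
Suppose that the field is regular, and let $V\Subset D'\Subset D$ and $t>0$.
\begin{enumerate}
\item[(a)] $\rho_{D,D'}(\|f\|_V>t)<\infty$.
\item[(b)] $\nu_D$-almost every $f$ is a bounded function. If the remainders are continuous, then $\nu_D$-almost every $f$ is continuous on $\C$.
\item[(c)] The Gaussian part $Y$ of $R_{D,D'}$ is a.s.\ locally bounded in $D'$. On $D'\times D'$, its covariance is a continuous kernel $C_{D,D'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $R$ and $\rho$ for $R_{D,D'}$ and $\rho_{D,D'}$.

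(a) Each point of $\overline V$ is the center of a disk $B$ with $\P(\osc_BR>t/4)<1/4$. Lemma \ref{l:sym} gives $\rho(\osc_Bf>t/2)<\infty$. For a fixed probability density $\varphi\in C_c^\infty(B)$ we have $\|f\|_B\le\osc_Bf+|f(\varphi)|$. Also $\rho(|f(\varphi)|>t/2)<\infty$, as for any L\'evy measure. Cover $\overline V$ by finitely many such disks.

(b) Apply Lemma \ref{l:sym} with $q=\|\cdot\|_V$ and let $t\to\infty$. This shows that $\rho$-almost every $f$ is locally bounded in $D'$. If $R$ is continuous in $D'$, apply it to $q_\delta(f)=\sup\osc_Bf$, where $B\subset V$ runs over disks of radius less than $\delta$. Then $\rho(q_\delta>t)\to0$ as $\delta\to0$, so $\rho$-almost every $f$ is continuous in $D'$.

Now let $B$ be any disk with rational center and radius, and choose $D^*\Supset D\cup B$. Since $\nu_D\le\nu_B+\rho_{D^*,B}$, almost every $f$ is either supported in $\overline B$ or locally bounded (respectively, continuous) in $B$. The support of $f$ is not a point, so each point of $\C$ lies in a rational disk for which the first alternative fails.

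(c) By Lemma \ref{l:sym}, $\|Y\|_V<\infty$ a.s., and $\osc_{B_{z,\varepsilon}}Y\to0$ in probability for each $z\in D'$. As $Y$ is Gaussian, $\E(Y(\varphi)-Y(\psi))^2\to0$ uniformly over probability densities $\varphi,\psi$ supported in $B_{z,\varepsilon}$. So local averages of $Y$ converge in $L^2(\P)$ to variables $Y(z)$, which depend continuously on $z$ in $L^2(\P)$. Take $C_{D,D'}(z,w)=\E\, Y(z)Y(w)$.
\end{proof}

\section{The jump part}\label{s:jump}

In Sections \ref{ss:small}--\ref{ss:ident} the field is regular. By \eqref{eq:mono} we can define the increasing limit
\[
\nu=\lim_{L\to\infty}\nu_{L\D}.
\]
It dominates every $\nu_D$ and is invariant under the maps $z\mapsto az+b$. For an open set $V$, let $\nu|_V$ be its restriction to $\{\supp f\subset V\}$.

The main task is to prove that $\nu$ is invariant under all conformal maps. Because the plane is two-dimensional, regularity forces $\nu_{L\D}$ to approximate $\nu$ with error $o(L^{-2})$. On the other hand, the flow of the vector field $z^3$ is defined on $L\D$ for a time of order $L^{-2}$. The error is thus negligible compared with the time step, and the flow preserves $\nu$ exactly.

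\subsection{A small scale estimate}\label{ss:small}

Let $E_{B,t}=\{f:\supp f\subset B,\ \|f\|_\infty>t\}$.

\begin{lemma}\label{l:key}
For every disk $B$ and all $t,\varepsilon>0$,
\begin{gather}
(\nu-\nu_{L\D})(E_{B,t})=o(L^{-2})\quad\text{as }L\to\infty,\label{eq:key}\\
\nu\big(E_{B,t}\cap\{\diam\supp f>\varepsilon\}\big)<\infty.\label{eq:locfin}
\end{gather}
\end{lemma}

\begin{proof}
We may take $B=B_{0,M}$. Let $a(L)=\rho_{2L\D,L\D}(E_{B,t})$ and $\rho=\rho_{3\D,\frac12\D}$. For $|x|\le1/4$, invariance under $z\mapsto x+z/L$ and \eqref{eq:mono} give
\[
a(L)=\rho_{B_{x,2},B_{x,1}}(E_{B_{x,M/L},t})\le\rho(E_{B_{x,M/L},t}).
\]
For large $L$ there are at least $cL^2$ such points $x$ for which the disks $B_{x,M/L}$ are disjoint and contained in $\frac13\D$. The corresponding events are disjoint, so
\[
cL^2a(L)\le\rho\big(\|f\|_{\frac13\D}>t,\ \diam\supp f\le2M/L\big).
\]
The right side tends to zero, by Lemma \ref{l:reg}(a) and because no support is a point. Summing $a(2^kL)$ over $k\ge0$ proves \eqref{eq:key}.

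By \eqref{eq:key}, it suffices to prove \eqref{eq:locfin} for $\nu_{L\D}$ with $L$ large. Cover $B$ by finitely many disks $B_{x_i,\varepsilon/4}$. Any $f$ in the event has $\|f\|_{B_{x_i,\varepsilon/4}}>t$ for some $i$, and is not supported in $\overline{B_{x_i,\varepsilon/2}}$. The mass of such $f$ is at most $\rho_{L\D,B_{x_i,\varepsilon/2}}(\|f\|_{B_{x_i,\varepsilon/4}}>t)$, which is finite.
\end{proof}

\subsection{From monotonicity to conformal restriction}

Call a conformal map $g$ on an open set $V$ \emph{good} if $g_*(\nu|_V)\le\nu$. Affine maps are good, and so are restrictions and compositions of good maps.

\begin{lemma}\label{l:limit}
Let $g$ be conformal on $V$. If, on every open $W\Subset V$, it is a uniform limit of good maps, then it is good.
\end{lemma}

\begin{proof}
Let $g_n\to g$ uniformly on $W$, and let $B$ be a disk containing $g_n(W)$ for all large $n$. If $\supp f\subset W$, then $(g_n)_*f\to g_*f$ in $\cH$. For an open set $O\subset\cH\setminus\{0\}$, Fatou's lemma gives
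\[
g_*(\nu|_W)(O)\le\liminf_n\,(g_n)_*(\nu|_W)(O)\le\nu|_B(O).
\]
The sets $\{\|f\|_\infty>1/k,\ \diam\supp f>1/k\}$ are open, cover $\cH\setminus\{0\}$, and have finite $\nu|_B$-mass by \eqref{eq:locfin}. So $\nu|_B$ is outer regular, and the inequality extends to Borel sets. Let $W$ increase to $V$.
\end{proof}

\begin{lemma}\label{l:flow}
Let $v$ be a polynomial and $\phi^v_s$ the flow of $\dot z=v(z)$. If the flow exists on $V$ up to time $s\in\R$, then $\phi_s^v$ is good on $V$.
\end{lemma}

\begin{proof}
The claim is clear if $\deg v\le1$. Let $v=az^k$ with $a\in\C$ and $k\in\{2,3\}$. Fix $W\Subset V$ and a disk $B$ containing the trajectories from $W$ up to time $s$. Fix $t>0$, and let $\nu^t$ be the restriction of $\nu$ to the conformally invariant set $\{\|f\|_\infty>t\}$. We have
\[
\phi^v_u(z)=z\,\big(1-(k-1)auz^{k-1}\big)^{-1/(k-1)}.
\]
So there is $c>0$ such that, for large $n$, the map $\phi^v_{s/n}$ is conformal near the closure of $L_n\D$, where $L_n=c\sqrt n$. It sends $\nu_{L_n\D}$ to $\nu_{\phi^v_{s/n}(L_n\D)}\le\nu$. By \eqref{eq:key},
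\[
(\phi^v_{s/n})_*(\nu^t|_B)\le\nu^t+\eta_n,
\]
where $\eta_n$ is a positive measure of mass $o(L_n^{-2})=o(1/n)$. All the measures $(\phi^v_{js/n})_*(\nu^t|_W)$, $0\le j\le n$, are carried by $\{\supp f\subset B\}$. We can therefore apply the inequality $n$ times. It follows that $(\phi^v_s)_*(\nu^t|_W)$ is at most $\nu^t$ plus a measure of mass $o(1)$. Let $n\to\infty$, then $t\to0$, and then let $W$ increase to $V$.

If the claim holds for $v$ and $w$, it holds for their real multiples. By Lemma \ref{l:limit}, it also holds for their sum and their Lie bracket, because of the product formulas
\[
\phi_s^{v+w}=\lim_n\big(\phi^v_{s/n}\circ\phi^w_{s/n}\big)^{n},\qquad
\phi_s^{[v,w]}=\lim_n\big(\phi^w_{-u_n}\circ\phi^v_{-u_n}\circ\phi^w_{u_n}\circ\phi^v_{u_n}\big)^{n}.
\]
Here $s>0$ and $u_n=\sqrt{s/n}$, and the convergence is locally uniform on the set where the limiting flow exists up to time $s$. Negative times follow by changing signs. Since $[z^2,az^k]=(k-2)az^{k+1}$, we obtain all polynomials.
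\end{proof}

\begin{proposition}\label{p:restr}\leavevmode
\begin{enumerate}
\item[(a)] Let $V$ be a finite disjoint union of simply connected domains, and let $(g_u)_{u\in[0,1]}$ be a $C^1$ family of conformal maps on $V$ with $g_0=\mathrm{id}$. Then $g_1$ is good.
\item[(b)] If $g$ is conformal on a simply connected domain $V\ne\C$, then $g_*(\nu|_V)=\nu|_{g(V)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Given $W\Subset V$, choose a finite disjoint union $Q\subset V$ of closed Jordan domains containing $\overline W$ in its interior. The vector field $v_u=(\partial_ug_u)\circ g_u^{-1}$ is holomorphic near $g_u(Q)$, a compact set with connected complement. By Runge's theorem and continuity in $u$, there are polynomials $p_u$, piecewise constant in $u$, for which $\sup_u\sup_{g_u(Q)}|p_u-v_u|$ is as small as we wish. By Gronwall's inequality, with the Lipschitz constant of $v_u$, the time one maps of $\dot z=p_u(z)$ are defined on $W$ and approximate $g_1$ uniformly there. These maps are compositions of polynomial flows. Apply Lemmas \ref{l:flow} and \ref{l:limit}.

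(b) It suffices to treat $V=\D$. The maps $g_u(z)=g(0)+(g(uz)-g(0))/u$ join an affine map to $g$. Applying (a) in both directions shows that $g$ and $g^{-1}$ are good. The two inequalities give equality.
\end{proof}

\subsection{Identification of the loops}\label{ss:ident}

Let $U(f)$ be the complement of the unbounded component of $\C\setminus\supp f$. A simply connected domain contains $\supp f$ if and only if it contains $U(f)$. If $g$ is conformal on such a domain, then $U(g_*f)=g(U(f))$.

\begin{lemma}\label{l:conn}
For $\nu$-almost every $f$, the set $U(f)$ is connected.
\end{lemma}

\begin{proof}
A compact set with connected complement is a decreasing intersection of finite disjoint unions of closed polygonal Jordan domains. So if $U(f)$ is disconnected, $\supp f$ is covered by $n\ge2$ rational polygonal Jordan domains $V_1,\dots,V_n$ that have disjoint closures and all meet $\supp f$. By countability, it suffices to fix these domains and $t>0$, and to show that
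\[
A=\{f:\supp f\subset V_1\cup\dots\cup V_n,\ \|f\|_{V_1}>t,\ V_2\cap\supp f\ne\emptyset\}
\]
is a null set. Its mass is finite by \eqref{eq:locfin}.

Let $\psi:\D\to V_2$ be a Riemann map. For $0<u\le1$, let $g_u$ equal $\psi(u\psi^{-1})$ on $V_2$ and the identity on the other $V_i$. This map is good by Proposition \ref{p:restr}(a). It sends $A$ into $A_u=A\cap\{V_2\cap\supp f\subset\psi(u\D)\}$, so $\nu(A)\le\nu(A_u)$. As $u\to0$ the sets $A_u$ decrease to the empty set, because the support of an element of $\cH$ has no isolated point. Hence $\nu(A)=0$.
\end{proof}

\begin{lemma}\label{l:werner}
Let $w:\cH\to[0,1]$ be measurable and vanish outside $\{0\in U(f),\ \|f\|_\infty>t\}$ for some $t>0$. Suppose that $w(g_*f)=w(f)$ whenever $g$ is conformal on a simply connected domain containing $U(f)$, with $g(0)=0$ and $g'(0)>0$. Then the image of $w\,d\nu$ under $f\mapsto U(f)$ is $c(w)\,\mu|_{\{0\in U\}}$ for a finite constant $c(w)$.
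\end{lemma}

\begin{proof}
Let $\widetilde\mu$ be the image measure, and set $\Lambda(D,D')=\widetilde\mu(U\subset D,\ U\not\subset D')$. This is finite by \eqref{eq:locfin}, and satisfies the hypotheses of Lemma \ref{l:cocycle} by Proposition \ref{p:restr}(b). So it is a constant $c(w)$ times \eqref{eq:werner} at $z=0$. By exhaustion, this identity extends to any bounded simply connected $D\ni0$ when $D'$ is a small centered disk. By subtraction, it extends to all nested pairs of such domains.

Both $\widetilde\mu$ and $c(w)\mu|_{\{0\in U\}}$ are carried by nondegenerate continua that contain $0$ and have connected complement. On this space, $\{U\subset D_1\}\cap\{U\subset D_2\}=\{U\subset D_3\}$, where $D_3$ is the component of $D_1\cap D_2$ containing $0$. This component is simply connected if $D_1$ and $D_2$ are. So these events are stable under intersections. Countably many of them separate points, so they generate the Borel $\sigma$-field. After restriction to $\{U\subset L\D,\ U\not\subset\varepsilon\D\}$, the two measures are finite and agree on these events. They are therefore equal.
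\end{proof}

\begin{proposition}\label{p:jump}
There is a decoration measure $\Pi$ such that $\nu$ is the image of $\mu\otimes\Pi$ under $(U,h)\mapsto h\circ g_U^{-1}$. Moreover, \eqref{eq:thin} holds.
\end{proposition}

\begin{proof}
First apply Lemma \ref{l:werner} to the indicator of $\{0\in U(f),\ \|f\|_\infty>t\}$. It shows that, almost everywhere on $\{0\in U(f)\}$, the set $U(f)$ is a closed Jordan domain with $0$ in its interior and with boundary of zero area.

Let $g_{U,z}$ be the Riemann map of the interior of $U$ with $g_{U,z}(0)=z$ and $g_{U,z}'(0)>0$. Equip $L^\infty(\D)$ with the $\sigma$-field generated by pairings with test functions. For a measurable set $A\subset\{\|h\|_\infty>t\}$, let $w_A(f)$ be the indicator that $U(f)$ is a closed Jordan domain with $0$ in its interior and that $f\circ g_{U(f),0}\in A$. This weight satisfies the hypotheses of Lemma \ref{l:werner}. Hence $\Pi(A)=c(w_A)$ defines a measure with $\Pi(\|h\|_\infty>t)<\infty$ for all $t>0$. Using translation invariance, we obtain for every $z\in\C$:
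\begin{equation}\label{eq:prod}
\text{under }\nu|_{\{z\in U(f)\}},\quad\big(U(f),\,f\circ g_{U(f),z}\big)\ \text{ has distribution }\ \mu|_{\{z\in U\}}\otimes\Pi.
\end{equation}

Rotation invariance of $\nu$ implies that of $\Pi$. Fix $z\ne0$, so that $\mu(0,z\in U)>0$, and compare \eqref{eq:prod} at $0$ and at $z$. We find that $\Pi$ is invariant under $M_U=g_{U,0}^{-1}\circ g_{U,z}$ for almost every $U$ containing both points. Such a map $M_U$ is a M\"obius automorphism of $\D$ that does not fix $0$. Together with the rotations, it generates all automorphisms. So $\Pi$ is a decoration measure.

By Lemma \ref{l:reg}(b), almost every $f$ is a nonzero bounded function. Thus $U(f)$ has positive area $|U(f)|$, and $f$ is recovered from the pair in \eqref{eq:prod}. For measurable $F\ge0$ this gives
\[
\int\frac{\one_{\{z\in U(f)\}}}{|U(f)|}\,F(f)\,\nu(df)=\iint\frac{\one_{\{z\in U\}}}{|U|}\,F(h\circ g_U^{-1})\,\mu(dU)\,\Pi(dh).
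\]
Integrating over $z\in\C$ proves the first claim.

By \eqref{eq:prod}, $U(h\circ g_U^{-1})=U$ almost everywhere. So $\nu^\Pi_D$ is the restriction of $\nu$ to $\{\supp f\subset\overline D\}$, and it dominates $\nu_D$. For large $L$, the difference $\nu_D^\Pi-\nu_D$ is the restriction of $(\nu-\nu_{L\D})+\rho_{L\D,D}$ to the same set. It is finite on $\{\|f\|_V>t\}$ by \eqref{eq:key} and Lemma \ref{l:reg}(a).
\end{proof}

\subsection{Existence of decorated layering numbers}

\begin{proposition}\label{p:exist}
Let $\Pi$ be a finite decoration measure carried by uniformly bounded functions that are continuous at $0$. The compensated sums of Poisson processes with intensities $\nu^\Pi_D$ form a regular conformal L\'evy field.
\end{proposition}

\begin{proof}
For $f=h\circ g_U^{-1}$, Sobolev embedding gives $\|f\|_\cH^2\le C\|f\|^2_{L^{4/3}}\le C(\diam U)^3$. This is $\nu_D^\Pi$-integrable, so the compensated sum converges in $L^2(\P;\cH)$. Property (A1) follows from the invariance of $\mu$ and $\Pi$. Property (A2) holds with $R_{D,D'}$ equal to the compensated sum over $U\subset\overline D$, $U\not\subset\overline{D'}$.

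Only finitely many of these $U$ meet a given $V\Subset D'$. A fixed point a.s.\ lies on none of their boundaries. By M\"obius invariance, their decorations are a.s.\ continuous at that point. By \eqref{eq:werner}, the compensator in $D'$ is the continuous function $\frac15\log(r_D/r_{D'})\int h(0)\,\Pi(dh)$.
\end{proof}

\section{The Gaussian part}\label{s:gauss}

\subsection{Identification of the covariance}

\begin{proposition}\label{p:nec}
If the field is regular, there is a unique finite measure $m$ such that $K_D=K^m_D$ for all $D\in\sD$.
\end{proposition}

\begin{proof}
\emph{Step 1: away from the diagonal.} The M\"obius group of $\D$ acts simply transitively on each level set of $G_\D$ in $\{z\ne w\}$. So on this set the invariant distribution $K_\D$ equals $F(G_\D)$, for a distribution $F$ on $(0,\infty)$. By conformal invariance, $K_D=F(G_D)$ off the diagonal of $D\times D$ for all $D$. Lemmas \ref{l:reg}(c) and \ref{l:cocycle}, together with translation invariance, give a constant $c\ge0$ such that
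\begin{equation}\label{eq:diag}
C_{D,D'}(z,z)=c\log\frac{r_D(z)}{r_{D'}(z)}.
\end{equation}

Let $v>0$ be a trigonometric polynomial on $\partial\D$, and let $p$ be a polynomial with $\operatorname{Re}p=v$ there. Let $D_s\Subset\D$ be the image of $\D$ under the flow of $-zp(z)$ at a small time $s>0$. Put
\[
P_\zeta(z)=\frac{1-|z|^2}{|\zeta-z|^2},\qquad H^v(z,w)=\frac1{2\pi}\int_{\partial\D}P_\zeta(z)P_\zeta(w)\,v(\zeta)\,|d\zeta|.
\]
The kernels $s^{-1}C_{\D,D_s}$ are positive definite. By Cauchy--Schwarz, \eqref{eq:diag} and \eqref{eq:had}, they are bounded in absolute value by $c\sqrt{H^v(z,z)H^v(w,w)}+o(1)$, locally uniformly as $s\to0$. By \eqref{eq:had} and the chain rule, they converge off the diagonal to $F'(G_\D)H^v$ as distributions.

The diagonal has measure zero. Hence $F'(G_\D)H^v$ is a locally bounded function on $\D\times\D$ that obeys the same bound and is positive definite against test functions. Since $H^v>0$, $F'$ is a function. Now let $v\,|d\zeta|/2\pi$ tend weakly to the unit mass at $1$. Then $H^v(z,w)\to P_1(z)P_1(w)$ locally uniformly. Dividing test functions by $P_1$, we conclude that $F'(G_\D)$ is positive definite and bounded by $c$. The Bochner--Godement theorem gives a unique finite $m$ with $F'(G_\D)=\Phi_m(d_\D)$ a.e. By \eqref{eq:Fm}, $F=F_m+c_0$ for a constant $c_0$.

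\emph{Step 2: the diagonal.} On $D\times D$, the distribution $Q_D=K_D-K_D^m-c_0$ is supported on the diagonal. On $D'\times D'$, the difference $Q_D-Q_{D'}$ is a locally integrable function, so it vanishes. The $Q_D$ are thus restrictions of a single distribution on $\C\times\C$, which is invariant under translations and dilations. It has the form $q(z-w)$, where $q$ is supported at $0$ and homogeneous of degree zero. Derivatives of the Dirac mass have negative degree, so $q=0$.

\emph{Step 3: the boundary.} Take $D^*\Supset D$. For $\varphi\in C_c^\infty(D^*)$ we have $K_D(\varphi,\varphi)\le K_{D^*}(\varphi,\varphi)\le C\|\varphi\|_{L^2}^2$. Test functions vanishing near $\partial D$ are dense in $L^2(D^*)$. It follows that $K_D=K^m_D+c_0\one_{D\times D}$ on all of $\C\times\C$.

Finally, let $\varphi$ and $\psi_r$ be the uniform probability densities on $\frac12\D$ and on $\D\setminus r\D$. Consider the nonnegative form $T_r=K_\D-K_{r\D}$. As $r\uparrow1$, we have $T_r(\varphi,\varphi)\to0$ by \eqref{eq:diag}. The bound $|K^m_\D|\le|m|G_\D$ gives $T_r(\psi_r,\psi_r)=O(1)$ and $T_r(\varphi,\psi_r)\to c_0$. By Cauchy--Schwarz, $c_0=0$.
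\end{proof}

\subsection{Existence and regularity}

\begin{proposition}\label{p:suff}
For every finite $m$, the kernels $K^m_D$ are the covariances of a Gaussian conformal L\'evy field $(\mathcal G_D^m)$. If $m$ is admissible, it has continuous remainders. If its remainders are locally bounded, then $m$ is admissible.
\end{proposition}

\begin{proof}
Let $(D_s)$ be the chain from $D'$ to $D$, and extend $G_{D_s}$ and $H_s$ by zero outside $D_s\times D_s$. For $z\ne w$, the function $s\mapsto G_{D_s}(z,w)$ is continuous and nondecreasing, and it is $C^1$ except at one point at most. By \eqref{eq:had} and \eqref{eq:Fm},
\begin{equation}\label{eq:int}
K^m_D(z,w)-K^m_{D'}(z,w)=\int_0^1\Phi_m\big(d_{D_s}(z,w)\big)\,H_s(z,w)\,ds.
\end{equation}
The integrand is a product of two positive definite kernels on $D_s$. It is dominated by $|m|H_s$, where $H_s\ge0$ and $\int_0^1H_s\,ds\le G_D$. So \eqref{eq:int} is positive definite against bounded functions on $\C$. Shrinking $D'$ to a point shows that $K^m_D$ is positive definite.

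The kernel $K^m_D$ and the kernel of $(1-\Delta)^{-1}$ have at most logarithmic singularities. Hence $K^m_D$ has finite trace as a covariance on $\cH$. This proves existence and (A2), and (A1) is clear from \eqref{eq:Km}.

Formula \eqref{eq:had} has the form $H_s(z,w)=\langle p_s(z),p_s(w)\rangle$, where $p_s$ is a smooth function with values in a Hilbert space. By \eqref{eq:int}, the remainder $Y$ satisfies, for $z,w\in D'$,
\[
\E(Y(z)-Y(w))^2=\int_0^1\Big(|m|\,\|p_s(z)-p_s(w)\|^2+2\big(|m|-\Phi_m(d_{D_s}(z,w))\big)H_s(z,w)\Big)ds.
\]
On a small disk $B\Subset D'$ we have $H_s\asymp1$ and $d_{D_s}(z,w)\asymp|z-w|$, uniformly in $s$. Lemma \ref{l:sph} then gives
\[
c\,\omega_m(|z-w|)^2\le\E(Y(z)-Y(w))^2\le C\big(|z-w|^2+\omega_m(|z-w|)^2\big),\qquad z,w\in B.
\]
Since $\omega_m$ is nondecreasing, \eqref{eq:DF} is equivalent to the finiteness of Dudley's entropy integral for a metric comparable to $\omega_m(|z-w|)$. If it holds, $Y$ has a continuous version by Dudley's theorem.

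Conversely, the stationary Gaussian field with covariance $\int e^{-\ell|z-w|^2}m(d\ell)$ has increment variance comparable to $\omega_m(|z-w|)^2$. If $Y$ is bounded on $B$, so is this field, by the Sudakov--Fernique inequality. Fernique's theorem states that a locally bounded stationary Gaussian field has a finite entropy integral, and this gives \eqref{eq:DF}. See \cite[Chapters 3, 11 and 13]{LT} for these three theorems.
\end{proof}

By Lemma \ref{l:reg}(c), the measure $m$ in Proposition \ref{p:nec} is therefore admissible. This completes the proof of Theorem \ref{thm:main}.

\subsection{Continuous remainders}\label{ss:cont}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
The fields $b\one_D+\mathcal G_D^m$ have continuous remainders by Proposition \ref{p:suff}. Conversely, suppose that $(X_D)$ has continuous remainders. By Lemma \ref{l:reg}(b) and Proposition \ref{p:jump}, the extension by zero of $h\circ g_U^{-1}$ is continuous on $\C$ for almost every $(U,h)$. So $\Pi$-almost every $h$ is continuous and tends to zero at $\partial\D$.

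By invariance, $\Pi(|h(z)|>t)$ does not depend on $z$. It tends to zero as $|z|\to1$, by dominated convergence, since $\Pi(\|h\|_\infty>t)<\infty$. Hence $\Pi=0$, and $X_D\eqd b_D+\mathcal G^m_D$ with $b_D\in\cH$ deterministic and conformally invariant.

M\"obius invariance makes $b_\D$ equal to a constant $b$ in $\D$. The difference $b_\D-b\one_\D$ is a rotation invariant element of $H^{-1}$ supported on the unit circle, so it is a multiple of arc length. Arc length is not invariant under the M\"obius action $g_*$, so this multiple is zero.
\end{proof}

\begin{remark}
Suppose that the remainders are harmonic. Take $v=1$ and $w=0$ in Step 1 of Proposition \ref{p:nec}. Then $H^v(z,0)=1$, so $\Phi_m(d_\D(z,0))$ is harmonic and radial, hence constant. Thus $m$ is a multiple of $\delta_0$, in agreement with \cite{BPR,BPR2}.
\end{remark}

\section{High intensity limits}\label{s:high}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
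Let $r=d_D(z,w)$ and $\sigma=\tanh^2(r/2)=e^{-2G_D(z,w)}$. Han, Wang and Zinsmeister \cite{HWZ} proved that
\[
K^{loop}_D(z,w)=-\tfrac1{10}\Big[\log\sigma+(1-\sigma)\,{}_3F_2\big(1,\tfrac43,1;\tfrac53,2;1-\sigma\big)\Big].
\]
This vanishes when $G_D=0$, and its derivative with respect to $G_D$ is
\[
\Phi(r)=\tfrac15\Big[1-\sigma\,{}_2F_1\big(1,\tfrac43;\tfrac53;1-\sigma\big)\Big].
\]
By \eqref{eq:Fm}, we must show that $\Phi=\Phi_m$. Put $x=\sigma/(1-\sigma)=(\cosh r-1)/2$, and let $Z$ have the $\mathrm{Beta}(\frac13,\frac43)$ distribution. Pfaff's transformation and Euler's integral give
\[
\Phi(r)=\frac15\Big[1-{}_2F_1\big(1,\tfrac13;\tfrac53;-\tfrac1x\big)\Big]=\frac15\,\E\frac{Z}{x+Z}=\frac25\,\E\frac{Z}{\cosh r+2Z-1}.
\]

Let $\mathsf P_\tau(y)={}_2F_1(\frac12+i\tau,\frac12-i\tau;1;\frac{1-y}2)$, so that $S_{1/4+\tau^2}(r)=\mathsf P_\tau(\cosh r)$. Mehler's formula \cite{Mehler} states that, for $u\ge1$ and $y>-1$,
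\[
\frac1{u+y}=\pi\int_0^\infty\frac{\tau\tanh(\pi\tau)}{\cosh(\pi\tau)}\,\mathsf P_\tau(u)\,\mathsf P_\tau(y)\,d\tau.
\]
Take $y=2Z-1$. The series defining $\mathsf P_\tau(y)$ has positive terms, and $|\mathsf P_\tau(u)|\le1$. So the case $u=1$ justifies the use of Fubini's theorem. We get $\Phi=\Phi_m$ with
\[
m(d\tau)=\frac{2\pi}5\,\frac{\tau\tanh(\pi\tau)}{\cosh(\pi\tau)}\,\E\big[Z\,\mathsf P_\tau(2Z-1)\big]\,d\tau.
\]
We have $\E Z=1/5$, and after weighting by $Z$ the variable $1-Z$ has the $\mathrm{Beta}(\frac43,\frac43)$ distribution. Integrating term by term,
\[
\E\big[Z\,\mathsf P_\tau(2Z-1)\big]=\tfrac15\,{}_3F_2\big(\tfrac12+i\tau,\tfrac12-i\tau,\tfrac43;1,\tfrac83;1\big).
\]
Whipple's theorem \cite[Section 3.4]{Bailey} says that, if $a+b=1$, $e+f=2c+1$ and $c>0$, then
\[
{}_3F_2(a,b,c;e,f;1)=\frac{2^{1-2c}\,\pi\,\Gamma(e)\Gamma(f)}{\Gamma(\frac{a+e}2)\Gamma(\frac{a+f}2)\Gamma(\frac{b+e}2)\Gamma(\frac{b+f}2)}.
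\]
These conditions hold here, and we obtain \eqref{eq:mloop}. By Stirling's formula, the density is of order $\tau^{-5/3}$ at infinity. Thus $\omega_m(r)=O(r^{1/3})$, and $m$ is admissible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nofree}]
For a conformal map $g$, the function $\log|(g(z)-g(w))/(z-w)|$ is smooth. So in every $D\in\sD$ the covariance is $-c\log|z-w|$ plus a $C^4$ function, with the same $c$. By independence, $R_{D,D'}$ is centered and has a $C^4$ covariance on $D'\times D'$. It therefore belongs a.s.\ to $H^2_{\mathrm{loc}}(D')$, and is continuous in $D'$ by Sobolev embedding. Theorem \ref{thm:cont} applies.
\end{proof}

\appendix
\section{Appendix: an estimate on spherical functions}

\begin{lemma}\label{l:sph}
There is $c>0$ such that, for all $\ell\ge0$ and $0\le r\le1$,
\[
c\min(1,\ell r^2)\le1-S_\ell(r)\le2\min(1,\ell r^2).
\]
\end{lemma}

\begin{proof}
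Let $\ell>0$ and $S=S_\ell$. The energy $\mathcal E=S^2+(S')^2/\ell$ satisfies $\mathcal E(0)=1$ and $\mathcal E'=-2\coth(r)(S')^2/\ell\le0$, so $|S|\le1$. The differential equation gives
\[
-S'(r)=\frac{\ell}{\sinh r}\int_0^rS(u)\sinh u\,du.
\]
Hence $|S'(r)|\le\ell\tanh(r/2)\le\ell r/2$ and $1-S(r)\le\ell r^2/4$. This proves the upper bound.

If $\ell r^2\le1$, then $S\ge3/4$ on $[0,r]$. The same formula gives $-S'(u)\ge c\ell u$ on this interval, which proves the lower bound in this range. If $\ell r^2>1$, then $\ell>1$, and we have $\mathcal E'(u)\le-c\ell u$ for $u\le\ell^{-1/2}$. Therefore $S(r)^2\le\mathcal E(\ell^{-1/2})\le1-c/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} E. Anders\'en and L. Lempert. On the group of holomorphic automorphisms of $\C^n$. \emph{Invent. Math.} 110:371--388, 1992.

\bibitem{AP} J. Aru and E. Powell. A characterisation of the continuum Gaussian free field in $d\ge2$ dimensions. arXiv:2103.07273, 2021.

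\bibitem{AW} J. Aru and G. Woessner. A martingale-type characterisation of the Gaussian free field and fractional Gaussian free fields. arXiv:2407.16261, 2024.

\bibitem{Bailey} W.N. Bailey. \emph{Generalized Hypergeometric Series}. Cambridge University Press, 1935.

\bibitem{Bauer} R.O. Bauer. A simple construction of Werner measure from chordal SLE$_{8/3}$. arXiv:0902.1626, 2009.

\bibitem{BJ} G. Baverez and A. Jego. The CFT of SLE loop measures and the Kontsevich--Suhov conjecture. arXiv:2407.09080, 2024.

\bibitem{BV} D. Beliaev and F. Johansson Viklund. Some remarks on SLE bubbles and Schramm's two-point observable. \emph{Comm. Math. Phys.} 320:379--394, 2013.

\bibitem{BPR} N. Berestycki, E. Powell and G. Ray. A characterisation of the Gaussian free field. \emph{Probab. Theory Related Fields} 176:1259--1301, 2020.

\bibitem{BPR2} N. Berestycki, E. Powell and G. Ray. $(1+\varepsilon)$-moments suffice to characterise the GFF. arXiv:2005.02349, 2020.

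\bibitem{CG} G. Cai and Y. Gao. Uniqueness of generalized conformal restriction measures and Malliavin--Kontsevich--Suhov measures for $c\in(0,1]$. arXiv:2502.05890, 2025.

\bibitem{CFGK} F. Camia, V.F. Foit, A. Gandolfi and M. Kleban. Scalar conformal primary fields in the Brownian loop soup. arXiv:2109.12116, 2021.

\bibitem{CGK} F. Camia, A. Gandolfi and M. Kleban. Conformal correlation functions in the Brownian loop soup. \emph{Nuclear Phys. B} 902:483--507, 2016.

\bibitem{CGPR} F. Camia, A. Gandolfi, G. Peccati and T.R. Reddy. Brownian loops, layering fields and imaginary Gaussian multiplicative chaos. arXiv:1908.05881, 2019.

\bibitem{CP} A. Chavez and D. Pickrell. Werner's measure on self-avoiding loops and welding. \emph{SIGMA} 10:081, 2014.

\bibitem{FoK} V.F. Foit and M. Kleban. New recipes for Brownian loop soups. arXiv:2007.01869, 2020.

\bibitem{Folland} G.B. Folland. \emph{A Course in Abstract Harmonic Analysis}. CRC Press, 1995.

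\bibitem{FK} B. Freivogel and M. Kleban. A conformal field theory for eternal inflation? \emph{J. High Energy Phys.} (12):019, 2009.

\bibitem{Gangolli} R. Gangolli. Positive definite kernels on homogeneous spaces and certain stochastic processes related to L\'evy's Brownian motion of several parameters. \emph{Ann. Inst. H. Poincar\'e B} 3:121--226, 1967.

\bibitem{GQW} M. Gordina, W. Qian and Y. Wang. Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra. arXiv:2407.09426, 2024.

\bibitem{HWZ} Y. Han, Y. Wang and M. Zinsmeister. On the Brownian loop measure. \emph{J. Stat. Phys.} 175:987--1005, 2019.

\bibitem{HN} H. Hedenmalm and P.J. Nieminen. The Gaussian free field and Hadamard's variational formula. \emph{Probab. Theory Related Fields} 159:61--73, 2014.

\bibitem{LW} G.F. Lawler and W. Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128:565--588, 2004.

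\bibitem{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem{MP} S. Maibach and E. Peltola. Universality of the conformal anomaly. arXiv:2608.23201, 2026.

\bibitem{Maitra} S. Maitra. The real layering field of Brownian loop soup and the Gaussian multiplicative chaos. arXiv:2510.22165, 2025.

\bibitem{Mehler} F.G. Mehler. Ueber eine mit den Kugel- und Cylinderfunctionen verwandte Function und ihre Anwendung in der Theorie der Elektricit\"atsvertheilung. \emph{Math. Ann.} 18:161--194, 1881.

\bibitem{Par} K.R. Parthasarathy. \emph{Probability Measures on Metric Spaces}. Academic Press, 1967.

\bibitem{Ros} J. Rosi\'nski. On path properties of certain infinitely divisible processes. \emph{Stochastic Process. Appl.} 33:73--87, 1989.

\bibitem{W} W. Werner. The conformally invariant measure on self-avoiding loops. \emph{J. Amer. Math. Soc.} 21:137--169, 2008.

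\end{thebibliography}
\end{document}
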